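\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.78]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DR}{_{\mathrm{dR}}}
\newcommand{\B}{_{\mathrm B}}
\newcommand{\Hod}{_{\mathrm{Hod}}}
\newcommand{\temp}{_{\mathrm{temp}}}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
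\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The de Rham moduli space determines the Riemann--Hilbert correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Betti moduli space of a smooth projective variety, together with the monodromy map, can be reconstructed from the de Rham moduli space regarded as an abstract algebraic variety. The reconstruction is a functor, defined by two growth conditions on holomorphic punctured discs. It follows that every algebraic morphism between de Rham moduli spaces is also algebraic for the Betti structures. The results hold in every dimension and for every reductive group, and the moduli spaces may be singular.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

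Let $X$ be a smooth connected complex projective variety and let $G$ be a reductive group. Flat $G$-connections on $X$ and representations of $\pi_1(X)$ in $G$ both have algebraic moduli. We write $M\DR(X,G)$ and $M\B(X,G)$ for the two moduli spaces, with their reduced structure. The Riemann--Hilbert correspondence compares them as follows.

\begin{thmintro}[{C.\ Simpson, see \cite[\S\S 7, 9]{SimII}}]\label{thm:Simpson}
Monodromy defines an isomorphism of complex analytic spaces
\[ M\DR(X,G)\an \simeq M\B(X,G)\an . \]
\end{thmintro}

M.\ Porta \cite{Porta} proved a version of this for perfect complexes over derived analytic bases. He closed his paper by pointing to its expected consequence for \emph{algebraic} stacks, later established with J.\ Holstein \cite{HP}:
\[ \mathbf{Map}(X\DR,\mathbf{Perf})\an \simeq \mathbf{Map}(X\B,\mathbf{Perf})\an . \]
These statements say that two algebraic objects have the same analytification. They say nothing about how the two algebraic structures are related, and the structures are very different. If $X$ is a curve of genus $g$ and $G=\Gm$, the Betti space is the torus $\Gm^{2g}$. The de Rham space is the universal vector extension of the Jacobian, on which every regular function is constant.

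The Betti space depends only on $\pi_1(X)$, so it cannot determine the de Rham space. In the other direction there are two questions.
\begin{enumerate}
\item Does the variety $M\DR(X,G)$ determine $M\B(X,G)$ and the monodromy map, once $X$, $G$ and the universal connection have been forgotten?
\item Is the correspondence natural with respect to \emph{all} algebraic morphisms between de Rham spaces, whether or not they have a modular interpretation?
\end{enumerate}
In rank one the group law answers both, because a morphism between universal vector extensions is a homomorphism up to translation. In higher rank there is no group law. We show that the answers are nevertheless positive.

What replaces the group law is a growth condition. Let $V\subset \bP^N$ be any quasi-projective variety and let $\varphi\colon\{|z|\ge 1\}\to V\an$ be holomorphic. We call $\varphi$ \emph{tempered} if, as $r\to\infty$,
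\begin{enumerate}
\item[(a)] the area of $\varphi(\{1\le|z|\le r\})$, counted with multiplicity, is $O(\log r)$;
\item[(b)] the mean of $\log^+\big(1/\dist(\varphi,\overline V\smallsetminus V)\big)$ on the circle $|z|=r$ is $o(\log r)$.
\end{enumerate}
These conditions do not depend on the embedding, and they are preserved by all morphisms of varieties. Our first result says that on a de Rham space they single out the families of connections whose monodromy has at most a pole.

\begin{thmintro}[cf.\ Theorem \ref{thm:main}]\label{thm:intro-arcs}
A holomorphic map $\varphi\colon\{|z|\ge1\}\to M\DR(X,G)\an$ is tempered if and only if the corresponding map to $M\B(X,G)$ is meromorphic at $z=\infty$.
\end{thmintro}

This gives a formula for the Betti space. For varieties $V$ and $S$, let $V\temp(S)$ be the set of holomorphic maps $S\an\to V\an$ that take meromorphic punctured discs to tempered ones. The presheaf $V\temp$ is defined for every variety $V$ and is functorial in $V$.

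\begin{thmintro}[cf.\ Theorem \ref{thm:main} and Corollary \ref{cor:functor}]\label{thm:intro-main}
The presheaf $M\DR(X,G)\temp$ is represented by $M\B(X,G)$, and its universal element is the Riemann--Hilbert isomorphism. Consequently, for any two pairs $(X,G)$ and $(X',G')$, every algebraic morphism
\[ M\DR(X,G)\longrightarrow M\DR(X',G') \]
is also an algebraic morphism $M\B(X,G)\to M\B(X',G')$.
\end{thmintro}

In particular, isomorphic de Rham spaces have isomorphic Betti spaces, and every automorphism of a de Rham space is an automorphism of the character variety. The theorems also hold for irreducible components, for normalizations, and for closed subvarieties that are algebraic for both structures. We deduce that whether a closed subvariety of a de Rham space is Betti algebraic depends only on its isomorphism class as an abstract variety (Corollary \ref{cor:bialg}).

\begin{rem}
Neither growth condition can be relaxed. Moreover, the naturality in Theorem \ref{thm:intro-main} is false for moduli stacks, which is why we work with moduli spaces. See Remarks \ref{rem:sharp} and \ref{rem:stacks}. We do not treat non-reduced or derived structures, nor non-compact $X$.
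\end{rem}

\begin{rem}
In rank one, the subvarieties that are algebraic for both structures were classified by Simpson \cite{SimSub}; see Pila--Tsimerman \cite{PT} for a recent treatment. In higher rank there are Torelli theorems that recover a curve from particular moduli spaces of connections, for example \cite{BN}. They determine the isomorphism class of the Betti space by first recovering $X$. Theorem \ref{thm:intro-main} does not pass through $X$, which cannot be recovered in general, and it applies to arbitrary morphisms.
\end{rem}

The proof has three parts. In \S\ref{sec:growth} we record that monodromy grows exponentially in the size of the connection. Estimates of this kind are known for generic pencils \cite{SimAsy} and for the holonomy of projective structures and opers \cite{DD,Cos}. We need a uniform version, and derive it from a matrix form of Nevanlinna's lemma on the logarithmic derivative. In \S\ref{sec:height} we bound the area of a Betti meromorphic disc by writing de Rham coordinates as Fredholm determinants. The coordinates are modelled on the Krichever map \cite{SW}, and the determinant estimate on the one used for transfer operators in \cite{GLZ}. The main step is the converse, in \S\ref{sec:reconstruction}. The Hitchin Hamiltonians live on the boundary of the de Rham space and do not extend holomorphically to the interior. They do extend smoothly, with an error small enough for the argument principle to survive along a tempered disc. This excludes an essential singularity of the monodromy.

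\bigskip
\paragraph{\textbf{Notations}}
A \emph{variety} is a reduced quasi-projective scheme over $\bC$, not necessarily irreducible. A function on a scheme of finite type is \emph{smooth} if it is locally the restriction of a $C^\infty$ function on an ambient manifold. Distances in projective space are chordal. We write $u\lesssim v$ if $u\le cv$ for a constant $c>0$.

On $\bC^*$ we use the coordinates $z=e^{s+i\theta}$ and the operators
\[ \partial=\tfrac12(\partial_s-i\partial_\theta),\qquad \dbar=\tfrac12(\partial_s+i\partial_\theta),\qquad \Delta=\partial_s^2+\partial_\theta^2 . \]
We write $\av{u}(s)$ for the mean of $u$ on the circle $|z|=e^s$, and $\osc u(s)$ for the difference between its maximum and minimum there.

\section{Review of the moduli spaces}\label{sec:review}

We begin with a standard fact of invariant theory, in the spirit of \cite{KN}.

\begin{lem}\label{lem:GIT}
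Let $H$ be a reductive group.
\begin{enumerate}
\item Let $W$ be a finite-dimensional representation of $H$ with a norm, and let $f_j$ be homogeneous generators of the ring of invariants, of degrees $d_j>0$. Then $\inf_{h\in H}\|hw\|\lesssim\max_j|f_j(w)|^{1/d_j}$.
\item If $Z\to Z/\!\!/H$ is a good quotient, every compact subset of $(Z/\!\!/H)\an$ is the image of a compact subset of $Z\an$.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors of minimal norm in their orbit form a closed cone, which meets every orbit closure. The only common zero of the $f_j$ on this cone is $0$. By homogeneity and compactness, $\|w\|\lesssim\max|f_j(w)|^{1/d_j}$ on the cone. This proves (1). For (2), work over affine open subsets of the quotient, embed their preimages equivariantly as closed subsets of representations, and intersect with the cone.
\end{proof}

Let $C$ be a smooth projective curve of genus at least $2$ with a base point, let $\Gamma=\pi_1(C)$, and fix $n\ge1$. We abbreviate $M\DR=M\DR(C,\GL_n)$ and $M\B=M\B(C,\GL_n)$. They are good quotients of the variety $R\DR$ of connections framed at the base point and of the variety $R\B=\Hom(\Gamma,\GL_n)$. Monodromy gives $R\DR\an\simeq R\B\an$ \cite[\S7]{SimII}.

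We will use the following facts on $\lambda$-connections. See \cite[\S4]{SimI} and \cite[\S\S4, 11]{SimHF}, and \cite{dCZ} for a detailed proof of the existence of the quotient in (3).

\begin{thm}[Simpson]\label{thm:Hodge}
\leavevmode
\begin{enumerate}
\item Framed semistable bundles on $C$ of rank $n$ and degree $0$ with a $\lambda$-connection are represented by a quasi-projective scheme $R\Hod$ over the $\lambda$-line. It has a quasi-projective good quotient $M\Hod$ by $\GL_n$. Scaling $\lambda$-connections defines an action of $\Gm$ on $M\Hod$, which lifts to an ample line bundle.
\item The reduced fibre of $M\Hod$ over $\lambda=1$ is $M\DR$. The fibre over $\lambda=0$ is the moduli scheme of Higgs bundles. The coordinates of the Hitchin map are regular functions of positive weight on this scheme, and their common zero set $N$ is the locus of nilpotent Higgs fields.
\item The open set $U=M\Hod\smallsetminus N$ has a geometric quotient $\overline M=U/\Gm$, which is a proper scheme. The open subset $\lambda\neq0$ of $\overline M$ is identified with the fibre over $\lambda=1$.
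\end{enumerate}
\end{thm}

Our results apply to the following class of varieties.

\begin{defin}
A \emph{Riemann--Hilbert space} is a variety $V$, together with a variety $V\B$ and an isomorphism $V\an\simeq V\B\an$, such that for some $C$ and $n$ there are finite morphisms $V\to M\DR$ and $V\B\to M\B$ with the same analytification.
\end{defin}

The variety $V\B$ is affine. The class is stable under passing to irreducible components, to normalizations, and to closed subsets that are algebraic in both $V$ and $V\B$.

\begin{lem}\label{lem:reduction}
For every smooth connected projective $X$ and every reductive $G$, the variety $M\DR(X,G)$, together with $M\B(X,G)$, is a Riemann--Hilbert space.
\end{lem}

\begin{proof}
Choose an embedding $G\subset\GL_n$ and a smooth complete intersection curve $C\subset X\times\bP^2$ of high degree. Restriction and extension of the structure group give morphisms $M\DR(X,G)\to M\DR$ and $M\B(X,G)\to M\B$ with the same analytification. The map $\Gamma\to\pi_1(X)$ is surjective, so $r$ generators of $\Gamma$ give closed embeddings of the two Betti spaces in $G^r/\!\!/G$ and $\GL_n^r/\!\!/\GL_n$. The map between these two quotients is finite by Vinberg's theorem \cite{Vin}. Hence the Betti morphism is finite. A morphism is finite if and only if its analytification is finite \cite[XII, 3.2]{SGA1}, so the de Rham morphism is finite too.
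\end{proof}

\section{The tempered shape}\label{sec:tempered}

An \emph{arc} in a variety $V$ is a holomorphic map $\varphi$ from a neighbourhood of $\{|z|\ge1\}\subset\bC$ to $V\an$. Fix a locally closed embedding $V\subset\bP^N$ and put $\partial V=\overline V\smallsetminus V$. The arc is \emph{meromorphic} if it extends holomorphically to $z=\infty$ as a map to $\overline V$.

Let $\omega$ be the Fubini--Study form for which lines have area $1$. Define $\kappa\ge0$ by $\varphi^*\omega=\kappa^2\,ds\wedge d\theta/2\pi$. Up to a constant, $\kappa$ is the norm of the derivative of $\varphi$. Put
\[ a_\varphi(s)=\int_0^s\av{\kappa^2},\qquad T_\varphi(s)=\int_0^s a_\varphi,\qquad m_\varphi(s)=\av{\log^+\frac1{\dist(\varphi,\partial V)}}(s), \]
with $m_\varphi=0$ if $\partial V$ is empty. Thus $T_\varphi$ and $m_\varphi$ are Nevanlinna's characteristic and proximity functions. If $u\not\equiv0$ is a holomorphic vector of homogeneous coordinates for $\varphi$, Jensen's formula gives
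\begin{equation}\label{eq:Jensen}
T_\varphi(s)\le\av{\log\|u\|}(s)+O(s).
\end{equation}
Equality holds if $u$ has no zeros, and such a $u$ exists because line bundles on an annulus are trivial. Classically, $\varphi$ is meromorphic if and only if it has finite area, that is, $T_\varphi=O(s)$.

\begin{defin}
An arc is \emph{tempered} if $T_\varphi(s)=O(s^2)$ and $m_\varphi(s)=o(s)$.
\end{defin}

Since $T_\varphi(s)\le s\,a_\varphi(s)\le T_\varphi(2s)$, the first condition says that
\[ \alpha(\varphi):=\limsup_{s\to\infty}a_\varphi(s)/s \]
is finite. This is the definition given in the introduction. A \emph{reparametrization} of $\varphi$ is an arc $\varphi(cz^e)$, with $c\ge1$ real and $e$ a positive integer. By the equality case of \eqref{eq:Jensen}, it is tempered if and only if $\varphi$ is.

\begin{lem}\label{lem:functorial}
Let $f\colon V\to V'$ be a morphism of embedded varieties and let $\varphi$ be an arc in $V$.
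\begin{enumerate}
\item We have $T_{f\varphi}=O(T_\varphi+s)$ and $m_{f\varphi}=O(m_\varphi+1)$. Hence being tempered or meromorphic is independent of the embedding and is preserved by $f$.
\item If $f$ is quasi-finite, then $T_\varphi=O(T_{f\varphi}+s)$.
\item If $f$ is finite, then $\varphi$ is tempered (resp.\ meromorphic) if and only if $f\varphi$ is.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Near one point of the image of $\varphi$, the morphism $f$ is given by a vector $F$ of homogeneous polynomials of some degree $d$. If $u$ represents $\varphi$ and has no zeros, then $F(u)\not\equiv0$ represents $f\varphi$. So $T_{f\varphi}\le d\,T_\varphi+O(s)$ by \eqref{eq:Jensen}.

The minimum of $\dist(f(x),\partial V')$ on the compact set $\{x\in V:\dist(x,\partial V)\ge t\}$ is a positive semialgebraic function of $t$. It is therefore bounded below by a power of $t$ as $t\to0$. This gives the bound on $m_{f\varphi}$, the cases of empty boundary being trivial.

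(2) By Zariski's main theorem, $V$ is a dense open subset of a variety $\overline V$ with a finite morphism $\bar f\colon\overline V\to\overline{V'}$. Embed $\overline V$ by a very ample power $\bar f^*\mathcal O(e)$. By (1) we may use this embedding. The two Fubini--Study metrics on this line bundle have bounded ratio, so Jensen's formula gives $T_\varphi=e\,T_{f\varphi}+O(s)$.

(3) If $f$ is finite, then $\partial V=\bar f^{-1}(\partial V')$. As $\bar f$ is Lipschitz, $m_\varphi\le m_{f\varphi}+O(1)$. Now apply (1) and (2).
\end{proof}

\begin{defin}
The \emph{tempered shape} of $V$ is the presheaf $V\temp$ on the category of varieties defined by
\[ V\temp(S)=\{\psi\colon S\an\to V\an\text{ holomorphic}\mid \psi\varphi\text{ is tempered for every meromorphic arc }\varphi\text{ in }S\}. \]
\end{defin}

By Lemma \ref{lem:functorial}, $V\mapsto V\temp$ is a functor. To compute it we will use that algebraicity can be tested on arcs.

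\begin{lem}\label{lem:arc-test}
Let $h$ be a holomorphic function on a variety $S$. If $h\varphi$ is meromorphic at $\infty$ for every meromorphic arc $\varphi$ in $S$, then $h$ is regular.
\end{lem}

\begin{proof}
We may assume $S$ affine. Let $S'$ be the normalization of an irreducible component. Choose a finite surjection $\pi\colon S'\to\bA^m$ that is \'etale over the origin. For $b\in\mathcal O(S')$, the trace $\Tr_\pi(hb)$ is an entire function. Over a line through the origin, the branches of $\pi^{-1}$ at infinity are parametrized by meromorphic arcs. So $\Tr_\pi(hb)$ has polynomial growth on each such line, and is a polynomial there. By Baire's theorem, only finitely many homogeneous terms of its Taylor series are non-zero. Thus $\Tr_\pi(hb)$ is a polynomial for every $b$.

The trace form is generically non-degenerate, so $h$ is rational on $S'$. Hence $vh=u$ on $S$ for regular functions $u,v$, with $v$ not a zero divisor. The analytic local rings are faithfully flat over the algebraic ones, so $v$ divides $u$ in $\mathcal O(S)$.
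\end{proof}

\section{Growth of the monodromy}\label{sec:growth}

We first extend the Hitchin Hamiltonians smoothly to $U$, and use them to measure the size of a connection.

Let $k$ be a common multiple of the weights of the Hitchin coordinates, and let $b_1,\dots,b_r$ be their powers of weight $k$. Since an ample line bundle is linearized, $U$ has a finite cover by $\Gm$-stable affine open sets $U_a$. Their images $\overline M_a=U_a/\!\!/\Gm$ form an open cover of $\overline M$. Extend $b_i$ from the closed subscheme $\lambda=0$ of $U_a$ to a regular function $b_{ia}$ of weight $k$ on $U_a$. On overlaps,
\begin{equation}\label{eq:overlap}
b_{ia}-b_{ia'}=\lambda\,c_{iaa'},\qquad c_{iaa'}\text{ regular of weight }k-1 .
\end{equation}
Choose a smooth partition of unity $\chi_a$ on $\overline M$ subordinate to the $\overline M_a$, and define on $U$
\[ P_i=\sum_a\chi_a b_{ia},\qquad \nu=\Big(|\lambda|^{2k}+\sum_i|P_i|^2\Big)^{1/2k}. \]
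We have $P_i=b_i$ where $\lambda=0$. So $\nu$ is continuous and positive, and $\nu(tx)=|t|\nu(x)$ for $t\in\bC^*$. Let $\rho\ge1$ be the restriction of $\nu$ to $M\DR=\{\lambda=1\}$.

By Chow's lemma in the form \cite[Corollary 2.6]{Con}, the inclusion of $M\DR$ in $\overline M$ extends to a morphism $\widetilde M\to\overline M$ from a projective compactification $\widetilde M$ of $M\DR$. The preimage of $M\DR$ is $M\DR$. From now on we embed $M\DR$ in projective space through $\widetilde M$.

\begin{lem}\label{lem:size}
\leavevmode
\begin{enumerate}
\item There is a compact subset $K\subset R\Hod\an$, lying over $U$, such that every $p\in M\DR$ is the class of $(E,\lambda^{-1}D)$ for some $(\lambda,E,D)\in K$ with $\lambda=1/\rho(p)$.
\item The functions $1+\log\rho$ and $1+\log^+\big(1/\dist(\cdot,\partial M\DR)\big)$ are bounded by constant multiples of each other.
\item For every arc $\varphi$ in $M\DR$ we have, with constants independent of $\varphi$,
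\[ |\dbar(P_i\circ\varphi)|\lesssim\kappa\,(\rho\circ\varphi)^{k-1},\qquad|\Delta\log(\rho\circ\varphi)|\lesssim\kappa^2 . \]
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:GIT}, a compact subset $K_0\subset U$ surjects onto $\overline M$. Hence $\{\nu=1\}=\{tx/\nu(x): x\in K_0,\ |t|=1\}$ is compact. It contains $\rho(p)^{-1}\cdot p$ for every $p\in M\DR$. Lift it to a compact subset of $R\Hod$, again by Lemma \ref{lem:GIT}.

(2) Over a neighbourhood of any point of $\overline M$, one of the functions $\lambda^k$, $b_{ia}$ is invertible. Call it $b$. Then
\begin{equation}\label{eq:local-rho}
\rho^{-2k}=\frac{|b|^2}{\nu^{2k}}\cdot\Big|\frac{\lambda^k}{b}\Big|^2 .
\end{equation}
The first factor is smooth and positive on this neighbourhood. The function $\lambda^k/b$ is regular and vanishes exactly on the boundary. Pulling back to $\widetilde M$, we see that $\rho^{-2k}$ is bounded above by a multiple of the distance to the boundary. By the {\L}ojasiewicz inequality it is bounded below by a multiple of a power of that distance.

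(3) If $\chi$ is a smooth function on an open subset of $\widetilde M$, then $|d(\chi\circ\varphi)|\lesssim\kappa$ and $|\Delta(\chi\circ\varphi)|\lesssim\kappa^2$ wherever $\varphi$ lies in a fixed compact subset. The logarithm of the second factor in \eqref{eq:local-rho} is harmonic along $\varphi$, so the second estimate follows by compactness of $\widetilde M$.

For the first, suppose $\varphi(z)$ lies in the support of $\chi_{a'}$. Since $\sum\chi_a=1$ and $\lambda=1$, equation \eqref{eq:overlap} gives, at $z$,
\[ \dbar(P_i\circ\varphi)=\sum_a\dbar(\chi_a\circ\varphi)\cdot c_{iaa'}\circ\varphi . \]
The function $|c_{iaa'}|/\nu^{k-1}$ is continuous on $\overline M_a\cap\overline M_{a'}$. It is therefore bounded on the intersection of the supports of $\chi_a$ and $\chi_{a'}$.
\end{proof}

On the Betti side, fix a closed embedding of $M\B$ in an affine space and put $\beta(p)=1+\log^+\|p\|$. To compare $\beta$ with $\rho$, write $C$ as the quotient of the unit disc $\mathbb D$ by $\Gamma$, with $0$ over the base point. Fix open discs $\Omega\Subset\Omega'\Subset\mathbb D$ centred at $0$ with $\Gamma\Omega=\mathbb D$. Fix also a finite symmetric generating set $\Sigma\subset\Gamma$ with $\overline{\Omega'}\subset\Sigma\Omega$.

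\begin{lem}\label{lem:logder}
Let $W\not\equiv0$ be a holomorphic map from $\Omega'$ to a fixed finite-dimensional normed space. If $\ell\ge1$ and $\sup_{\Omega'}\|W\|\le e^\ell\sup_\Omega\|W\|$, then $\int_\Omega\|W'\|/\|W\|\lesssim\ell$.
\end{lem}

\begin{proof}
We may assume that the norm is Hermitian and, after rescaling, that $\Omega'$ is the unit disc. Let $\|W\|$ attain its maximum on $\overline\Omega$ at $x_0$. Choose an orthonormal basis in which all coordinates $u_i$ of $W$ are equal at $x_0$. As $\|W'\|/\|W\|\le\sum|u_i'/u_i|$, it suffices to treat a scalar function $u$ with $|u|\le1$ and $-\log|u(x_0)|\lesssim\ell$.

Write $u=e^h\prod_aB_a$, where the $B_a$ are Blaschke factors and $\operatorname{Re}h\le0$. Both $-\operatorname{Re}h(x_0)$ and $-\sum\log|B_a(x_0)|$ are $O(\ell)$. Harnack's inequality gives $|h'|\lesssim\ell$ on $\Omega$. Finally,
\[ \int_\Omega\Big|\frac{B_a'}{B_a}\Big|=\int_\Omega\frac{1-|a|^2}{|x-a|\,|1-\bar ax|}\lesssim1-|a|^2\lesssim-\log|B_a(x_0)| . \qedhere\]
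\end{proof}

\begin{lem}\label{lem:nilpotent}
Let $Y$ be a holomorphic function with values in $\GL_n(\bC)$, and let $\mathcal N$ be the set of nilpotent matrices. At every point,
\[ \dist(Y'Y^{-1},\mathcal N)\lesssim\sum_{j=1}^n\frac{\|(\Lambda^jY)'\|}{\|\Lambda^jY\|}, \]
with a constant depending only on $n$.
\end{lem}

\begin{proof}
We use operator norms. At the given point choose orthonormal bases with $Yv_i=y_ie_i$ and $y_1\ge\dots\ge y_n>0$. Let $(B_{li})$ be the matrix of $B=Y'Y^{-1}$ in the basis $(e_i)$. Then $\|\Lambda^jY\|=y_1\cdots y_j$, and
\[ (\Lambda^jY)'(v_1\wedge\dots\wedge v_j)=y_1\cdots y_j\sum_{i\le j}e_1\wedge\dots\wedge Be_i\wedge\dots\wedge e_j . \]
The coordinates of the last sum include $B_{11}+\dots+B_{jj}$, and $\pm B_{li}$ for $i\le j<l$. So the right-hand side of the lemma controls all the $B_{li}$ with $l\ge i$. Replacing these entries by zero leaves a nilpotent matrix.
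\end{proof}

\begin{prop}\label{prop:growth}
On $M\DR\an\simeq M\B\an$ we have $\beta\lesssim\rho\lesssim\beta$.
\end{prop}

\begin{proof}
Fix a closed disc $\Omega''\subset\mathbb D$ centred at $0$ and containing $\Sigma\overline\Omega$. At a point of $R\Hod$, a trivialization of the pullback of the bundle to $\mathbb D$ extends, by Cartan's theorem B, to a trivialization near $\Omega''$ for all nearby points. So $K$ is a finite union of compact pieces over each of which the universal bundle is trivialized on $\Omega''$.

Represent $p\in M\DR$ by a point $t=(\lambda,E,D)$ of one of these pieces, with $\lambda=1/\rho(p)$. A fundamental solution $Y$ of $\lambda^{-1}D$ and its monodromy representation $\sigma$ satisfy
\begin{equation}\label{eq:ODE}
\lambda Y'(x)=A(x,t)Y(x)\ \text{ on }\Omega'',\qquad Y(\gamma x)=J_\gamma(x,t)\,Y(x)\,\sigma(\gamma)^{-1}\ \text{ for }\gamma\in\Sigma,\ x\in\Omega .
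\end{equation}
Here the connection matrix $A$ and the changes of frame $J_\gamma^{\pm1}$ are continuous in $t$ and uniformly bounded. Changing $Y$ replaces $\sigma$ by an arbitrary conjugate.

Take first $Y(0)=1$. Gronwall's inequality gives $\|Y^{\pm1}\|\le e^{O(\rho)}$, so $\|\sigma(\gamma)\|\le e^{O(\rho)}$ for $\gamma\in\Sigma$. The coordinates on $M\B$ are polynomials in the entries of these matrices. Hence $\beta\lesssim\rho$.

For the other inequality, apply Lemma \ref{lem:GIT}(1) to the tuple $(\sigma(\gamma))_{\gamma\in\Sigma}$. It lets us choose $Y$ so that $\|\sigma(\gamma)\|\le e^{O(\beta)}$ for $\gamma\in\Sigma$. The second equation in \eqref{eq:ODE} then gives
\[ \sup_{\Omega'}\|\Lambda^jY\|\le e^{O(\beta)}\sup_\Omega\|\Lambda^jY\|\qquad(1\le j\le n). \]
Since $Y'Y^{-1}=A/\lambda$, Lemmas \ref{lem:logder} and \ref{lem:nilpotent} yield
\[ |\lambda|+\int_\Omega\dist\big(A(\cdot,t),\mathcal N\big)\lesssim|\lambda|\,\beta(p). \]
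The left-hand side is a continuous function of $t$ on the whole compact piece. It never vanishes there: if $\lambda=0$, then $A$ is the matrix of a Higgs field that is not nilpotent, because $K$ lies over $U$. So it has a positive lower bound, and $\rho(p)=1/|\lambda|\lesssim\beta(p)$.
\end{proof}

\section{Fredholm determinants}\label{sec:height}

Proposition \ref{prop:growth} controls the distance from an arc to the boundary of $M\DR$, but not its area. For that we need algebraic coordinates on $R\DR$ that can be estimated in terms of the monodromy.

As $R\DR$ is of finite type, there is a line bundle $L$ on $C$ such that $E\otimes L$ is globally generated and $H^1(E\otimes L)=0$ for every point $(E,\nabla)$ of $R\DR$. Put $d=h^0(E\otimes L)$. Trivialize the pullback of $L$ to $\mathbb D$, with factor of automorphy $j_\gamma$. If the framed connection has monodromy $\sigma$, its flat frame identifies $H^0(E\otimes L)$ with
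\[ \mathcal S_\sigma=\{f\colon\mathbb D\to\bC^n\text{ holomorphic}\mid f(\gamma x)=j_\gamma(x)\sigma(\gamma)f(x)\text{ for all }\gamma\in\Gamma\}. \]

\begin{lem}\label{lem:Krichever}
For $e$ large, the images of the spaces $\mathcal S_\sigma$ in $(\bC[x]/x^e)^n$ define an injective algebraic morphism $\iota\colon R\DR\to\mathrm{Gr}(d,ne)$.
\end{lem}

\begin{proof}
The spaces $H^0(E\otimes L)$ form an algebraic vector bundle on $R\DR$. The connection and the framing trivialize $E$ on each infinitesimal neighbourhood of the base point, algebraically in families. So taking jets is a morphism of algebraic vector bundles. The loci where it is not injective form a decreasing sequence of Zariski closed sets with empty intersection. They are therefore empty from some $e_0$ on, and we obtain morphisms $\iota_e$ for $e\ge e_0$.

The closed sets $\{(p,p'):\iota_e(p)=\iota_e(p')\}$ decrease with $e$, so they stabilize. Let $(p,p')$ lie in all of them, with monodromies $\sigma$ and $\sigma'$. Each $f\in\mathcal S_\sigma$ agrees to any given order with an element of $\mathcal S_{\sigma'}$. That element is determined by its image modulo $x^{e_0}$, so it does not depend on the order and equals $f$. The values of such $f$ span $\bC^n$, so $\sigma=\sigma'$ and $p=p'$.
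\end{proof}

\begin{prop}\label{prop:height}
Let $z\mapsto\sigma_z$ be an arc in $R\B$. Let $\ell(s)\ge1$ be such that $\|\sigma_z(\gamma)\|\le e^{\ell(s)}$ for $\gamma\in\Sigma$ and $|z|=e^s$. Then the corresponding arc $\varphi$ in $M\DR$ satisfies
\[ T_\varphi(s)=O\big(\ell(s)^2+s\big). \]
\end{prop}

\begin{proof}
By Lemma \ref{lem:functorial}, applied to $\iota$ and to $R\DR\to M\DR$, it is enough to prove the estimate for the arc in the Grassmannian. By \eqref{eq:Jensen}, it is enough to find holomorphic Pl\"ucker coordinates of size $e^{O(\ell^2)}$.

Let $H$ be the Hardy space of $\bC^n$-valued functions on $\Omega'$. Define a bounded operator
\[ \delta_z\colon H\to H':=\bigoplus_\gamma L^2(\Omega'\cap\gamma^{-1}\Omega',\bC^n),\qquad\delta_zf=\big(f\circ\gamma-j_\gamma\sigma_z(\gamma)f\big)_\gamma . \]
The sum is finite, and $\|\delta_z\|\le e^{O(\ell)}$. Since $\Omega'$ surjects onto $C$, the kernel of $\delta_z$ is $\mathcal S_z:=\mathcal S_{\sigma_z}$.

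Partition the circle $\partial\Omega'$ into Borel sets $I_\gamma\subset\gamma\Omega$, for $\gamma\in\Sigma$. For $f\in H$, consider the function on $\partial\Omega'$ equal to $(j_\gamma\sigma_z(\gamma)f)\circ\gamma^{-1}$ on $I_\gamma$. Let $Q_zf$ be its orthogonal projection to $H$. Then $Q_zf=f$ for $f\in\mathcal S_z$. Moreover $Q_zf$ depends only on the values of $f$ on $\Omega$. If $q<1$ is the ratio of the radii of $\Omega$ and $\Omega'$, it follows that
\begin{equation}\label{eq:decay}
\|Q_zf\|\lesssim e^{\ell}q^j\|f\|\qquad\text{whenever $f$ vanishes to order $j$ at }0 .
\end{equation}
In particular $Q_z$ is of trace class, and $1-Q_z$ is Fredholm of index $0$.

Fix $z_0$ and a bounded map $\epsilon\colon H\to\bC^d$ that is bijective on $\mathcal S_{z_0}$. Then $(\delta_{z_0},\epsilon)$ is injective. Let $H_0$ be a complement to the image of $1-Q_{z_0}$. We can choose bounded maps $B_1\colon H'\to H_0$ and $B_2\colon\bC^d\to H_0$ such that $B_1\delta_{z_0}+B_2\epsilon$ sends $\ker(1-Q_{z_0})$ isomorphically onto $H_0$. Put
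\[ F_z=-Q_z+B_1\delta_z+B_2\epsilon . \]
This is a holomorphic family of trace class operators. The operator $1+F_{z_0}$ is injective, hence invertible.

For $f\in\mathcal S_z$ we have $(1+F_z)f=B_2\epsilon f$. If $1+F_z$ is invertible, $\epsilon$ is thus injective on $\mathcal S_z$, and bijective because $\dim\mathcal S_z=d$. Let $v_1,\dots,v_d$ be the images under $B_2$ of the standard basis. We conclude that the vectors $(1+F_z)^{-1}v_i$ form a basis of $\mathcal S_z$ whenever $\det(1+F_z)\ne0$.

The operator $F_z+Q_z$ has bounded rank and norm $e^{O(\ell)}$. By \eqref{eq:decay}, the $j$-th singular value of $F_z$ is therefore at most $e^{O(\ell)-cj}$ for some $c>0$. Weyl's inequality \cite[Chapter 3]{Simon} gives
\[ \log|\det(1+F_z)|\le\sum_{j\ge1}\log\big(1+e^{O(\ell)-cj}\big)=O(\ell^2). \]
The same holds after adding a fixed operator of rank one to $F_z$. For a bounded linear form $\xi$ on $H$,
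\[ \det(1+F_z)\cdot\xi\big((1+F_z)^{-1}v_i\big)=\det(1+F_z+v_i\otimes\xi)-\det(1+F_z). \]
Let $\xi$ run through the Taylor coefficients of order less than $e$. We obtain a holomorphic $ne\times d$ matrix with entries of size $e^{O(\ell^2)}$, whose columns span the image of $\mathcal S_z$ outside a discrete set. Its maximal minors are the required coordinates.
\end{proof}

\begin{cor}\label{cor:mero-tempered}
An arc that is meromorphic in $M\B$ is tempered in $M\DR$.
\end{cor}

\begin{proof}
The map $R\B\to M\B$ is surjective, and the field of convergent Puiseux series is algebraically closed. So a reparametrization of the arc lifts to a meromorphic arc in $R\B$. Proposition \ref{prop:height} applies with $\ell(s)=O(s)$ and gives $T_\varphi=O(s^2)$. Along the arc $\beta=O(s)$, so $\rho=O(s)$ by Proposition \ref{prop:growth}. Lemma \ref{lem:size}(2) gives $m_\varphi=O(\log s)$.
\end{proof}

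\section{Reconstruction of the Betti moduli space}\label{sec:reconstruction}

The converse of Corollary \ref{cor:mero-tempered} rests on two lemmas about functions on a half-cylinder. If a vector-valued function $\Psi$ is holomorphic, then $\av{\log|\Psi|}$ is convex in $s$, so it is bounded above as soon as it is $o(s)$. The first lemma says what remains of this when $\Psi$ is only approximately holomorphic.

\begin{lem}\label{lem:winding}
Let $\Psi$ be a smooth map from $\{s\ge1\}$ to $\bC^N\smallsetminus\{0\}$. Put
\[ \mu=\av{\log|\Psi|},\qquad\varepsilon=\av{\frac{|\dbar\Psi|^2}{|\Psi|^2}},\qquad\delta=\limsup_{S\to\infty}\frac1S\int_1^Ss^2\varepsilon(s)\,ds . \]
If $\mu(s)=o(s)$ and $\delta<\infty$, then
\[ \limsup_{s\to\infty}\frac{\mu(s)}{\log s}\le4\delta+2\sqrt\delta . \]
\end{lem}

\begin{proof}
Write $(\cdot,\cdot)$ for the Hermitian product, linear in the first variable. Since $\partial_s=-i\partial_\theta+2\dbar$, we have $\mu'=w+e$, where
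\[ w=\av{\frac{\operatorname{Im}(\partial_\theta\Psi,\Psi)}{|\Psi|^2}},\qquad e=2\av{\frac{\operatorname{Re}(\dbar\Psi,\Psi)}{|\Psi|^2}},\qquad|e|\le2\sqrt\varepsilon . \]
Let $\perp$ denote the component orthogonal to $\Psi$. Stokes' formula for the form $\operatorname{Im}(d\Psi,\Psi)/|\Psi|^2$ gives
\[ w'=2\av{\frac{\operatorname{Im}\big((\partial_\theta\Psi)^\perp,(\partial_s\Psi)^\perp\big)}{|\Psi|^2}}=2\av{\frac{|(\partial\Psi)^\perp|^2-|(\dbar\Psi)^\perp|^2}{|\Psi|^2}}\ge-2\varepsilon . \]
Integrating by parts in the definition of $\delta$, we find
\[ \int_S^\infty\varepsilon\le\frac{2\delta+o(1)}S,\qquad\int_1^Ss\,\varepsilon(s)\,ds\le(\delta+o(1))\log S . \]
By the second bound and the Cauchy--Schwarz inequality, $\int_1^S|e|\le(2\sqrt\delta+o(1))\log S$.

The function $w(s)-2\int_s^\infty\varepsilon$ is non-decreasing. If it took a positive value, $w$ would eventually exceed a positive constant and $\mu$ would grow at least linearly. Hence
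\[ w(s)\le2\int_s^\infty\varepsilon\le\frac{4\delta+o(1)}s . \]
Integrating $\mu'=w+e$ gives the result.
\end{proof}

\begin{lem}\label{lem:oscillation}
Let $u\ge0$ be smooth on $\{s\ge0\}$. If $\av u=O(s)$ and $\int_0^S\av{|\Delta u|}=O(S)$, then $\int_1^S\osc u=O(S)$.
\end{lem}

\begin{proof}
On the full cylinder consider the kernel
\[ \mathcal G(s,\theta)=\frac1{2\pi}\log\big|1-e^{-|s|+i\theta}\big|=-\frac1{4\pi}\sum_{j\ne0}\frac{e^{-|js|+ij\theta}}{|j|} . \]
Let $f$ be $\Delta u$, extended by zero to $s<0$, and put $v=\mathcal G*f$. We have $2\pi|\mathcal G|\le g(s):=-\log(1-e^{-|s|})$, and $g$ is integrable with exponential decay. So the convolution converges, $|v|\le g*\av{|f|}$, and
\[ \int_0^S\max_\theta|v|\,ds=O(S). \]
The Fourier expansion of $\mathcal G$ shows that $\av v=0$ and $\Delta v=f-\av f$. Therefore $h=u-\av u-v$ is harmonic for $s>0$ and has mean zero on each circle. For $j\neq0$, its $j$-th Fourier coefficient is a combination of $e^{|j|s}$ and $e^{-|j|s}$. Since $\int_0^S\av{|h|}=O(S^2)$, the growing exponentials do not occur. So $h$ is bounded for $s\ge1$, and $\osc u\le2\max_\theta|v|+O(1)$.
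\end{proof}

We can now prove the key extension property.

\begin{prop}\label{prop:extension}
An arc $\varphi$ that is tempered in $M\DR$ is meromorphic in $M\B$. If $\deg\varphi\geq 0$ denotes the largest pole order of its Betti coordinates, then
\[ (\deg\varphi)^2\lesssim\alpha(\varphi), \]
with a constant independent of $\varphi$.
\end{prop}

\begin{proof}
We regard $\rho$, $\beta$ and the $P_i$ as functions on the half-cylinder through $\varphi$. By Lemma \ref{lem:size}(2), $\av{\log\rho}=o(s)$. For $\tau>0$ put
\[ \eta(\tau)=\limsup_{S\to\infty}\frac1S\int_1^S\av{\min(1,\tau s/\rho)^2}ds . \]
We claim that there is a constant $c_0>0$, independent of $\varphi$ and $\tau$, such that
\begin{equation}\label{eq:key}
\frac{\alpha(\varphi)}{\tau^2}+\eta(\tau)\ge c_0 .
\end{equation}

To prove it we apply Lemma \ref{lem:winding} to
\[ \Psi=\big((\tau s)^k,1,P_1,\dots,P_r\big),\qquad|\Psi|^2=(\tau s)^{2k}+\rho^{2k}. \]
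Here $\mu(s)=o(s)$ and $\mu(s)\ge k\log(\tau s)$. Put $R=|\Psi|^{1/k}$, so that $R\ge\max(\tau s,\rho)$. Lemma \ref{lem:size}(3) gives
\[ \frac{|\dbar\Psi|}{|\Psi|}\lesssim\frac{\kappa\rho^{k-1}}{R^k}+\frac1s\Big(\frac{\tau s}R\Big)^k\le\frac1s\Big(\frac\kappa\tau+\min(1,\tau s/\rho)\Big). \]
Hence $\delta\lesssim\alpha(\varphi)/\tau^2+\eta(\tau)$, which is finite. Lemma \ref{lem:winding} gives $1\le k\le4\delta+2\sqrt\delta$, so $\delta\ge1/16$. This proves \eqref{eq:key}.

Suppose that some Betti coordinate of $\varphi$ has an essential singularity at $\infty$. By Cauchy's inequalities $s^{-1}\max_\theta\beta\to\infty$, and so $s^{-1}\max_\theta\rho\to\infty$ by Proposition \ref{prop:growth}. The function $\log\rho$ satisfies the hypotheses of Lemma \ref{lem:oscillation}, by Lemma \ref{lem:size}(3) and the bound $a_\varphi=O(s)$. For $b>0$, the set of $s$ with $\osc\log\rho(s)>b$ therefore has upper density $O(1/b)$. Outside this set, $\min_\theta\rho\ge e^{-b}\max_\theta\rho$, so $\tau s/\rho$ tends to $0$ uniformly in $\theta$. Thus $\eta(\tau)=O(1/b)$ for every $b$, that is, $\eta(\tau)=0$. This holds for every $\tau$, and contradicts \eqref{eq:key} when $\tau$ is large. So $\varphi$ is meromorphic in $M\B$.

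Finally, suppose that $\deg\varphi\ge1$. By Proposition \ref{prop:growth}, $\rho\ge c\,s\deg\varphi$ for large $s$, with $c>0$ independent of $\varphi$. Then $\eta(\tau)\le\tau^2/(c\deg\varphi)^2$. Taking $\tau^2=c_0(c\deg\varphi)^2/2$ in \eqref{eq:key} gives $\alpha(\varphi)\ge(c_0c\deg\varphi)^2/4$.
\end{proof}

By Lemma \ref{lem:reduction}, the following theorem and its first corollary contain Theorems \ref{thm:intro-arcs} and \ref{thm:intro-main}.

\begin{thm}\label{thm:main}
Let $V$ be a Riemann--Hilbert space. An arc is tempered in $V$ if and only if it is meromorphic in $V\B$. For every variety $S$ we have an equality
\[ V\temp(S)=\Hom(S,V\B) \]
of subsets of $\Hom(S\an,V\an)$.
\end{thm}

\begin{proof}
For $V=M\DR$, the statement on arcs is Corollary \ref{cor:mero-tempered} together with Proposition \ref{prop:extension}. The general case follows from Lemma \ref{lem:functorial}(3), applied to the finite morphisms $V\to M\DR$ and $V\B\to M\B$.

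Thus $V\temp(S)$ consists of the holomorphic maps $S\an\to V\B\an$ that preserve meromorphic arcs. Every morphism $S\to V\B$ has this property. Conversely, $V\B$ is affine, and the coordinates of a map with this property are regular by Lemma \ref{lem:arc-test}.
\end{proof}

\begin{cor}\label{cor:functor}
Every algebraic morphism $f\colon V\to V'$ between Riemann--Hilbert spaces is also an algebraic morphism $V\B\to V'\B$. In particular, a variety has at most one structure of Riemann--Hilbert space, up to unique isomorphism.
\end{cor}

\begin{proof}
The isomorphism $V\B\an\to V\an$ belongs to $V\temp(V\B)$. By Lemma \ref{lem:functorial}(1), its composite with $f$ belongs to $V'\temp(V\B)=\Hom(V\B,V'\B)$. For the last statement take $f$ to be the identity.
\end{proof}

\begin{cor}\label{cor:bialg}
Let $W$ be a closed subvariety of a Riemann--Hilbert space $V$. Then $W$ is algebraic in $V\B$ if and only if there is a morphism with dense image from a Riemann--Hilbert space to $W$. In particular, this property depends only on the abstract variety $W$.
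\end{cor}

\begin{proof}
If $W$ is algebraic in $V\B$, it is itself a Riemann--Hilbert space. Conversely, let $V'\to W$ have dense image. By Corollary \ref{cor:functor}, the image is constructible in both $V$ and $V\B$. Both of its Zariski closures then coincide with its closure in the classical topology, which is $W$.
\end{proof}

\begin{rem}\label{rem:sharp}
Both conditions in the definition of a tempered arc are optimal.

A meromorphic arc in $M\DR$ that tends to the boundary has $T_\varphi=O(s)$, and $m_\varphi$ grows exactly linearly. It is not tempered, hence not meromorphic in $M\B$. So $o(s)$ cannot be replaced by $O(s)$.

Next take $n=2$ and a surjection from $\Gamma$ to the free group on two generators. Send the generators to
\[ \begin{pmatrix}1&u(z)\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\1&1\end{pmatrix}, \]
whose product has trace $2+u(z)$. Let $\psi(s)\le s$ tend to infinity, as slowly as we like. There is a transcendental entire function $u$ with $\log|u|\le s\psi(s)$ for large $s$. The resulting arc is not meromorphic in $M\B$. Yet $T_\varphi=O(s^2\psi^2)$ by Proposition \ref{prop:height}, and $m_\varphi=O(\log s)$ by Proposition \ref{prop:growth}.
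\end{rem}

\begin{rem}\label{rem:stacks}
Corollary \ref{cor:functor} does not extend to morphisms into the moduli stacks of \cite{Porta,HP}, already for line bundles on a point. Indeed, take $n=1$. The map from $M\DR$ to the Jacobian is a homotopy equivalence, so the pullback of a theta bundle has non-zero first Chern class. All algebraic line bundles on the torus $M\B$ are trivial. Thus the corresponding morphism $M\DR\to\mathrm B\Gm\subset\mathbf{Perf}$ has no algebraic Betti counterpart.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BN} I.~Biswas and J.~Nagel, \emph{A Torelli type theorem for the moduli space of rank two connections on a curve}, C.~R.\ Math.\ Acad.\ Sci.\ Paris \textbf{341} (2005), 617--622.

\bibitem{Con} B.~Conrad, \emph{Deligne's notes on Nagata compactifications}, J.\ Ramanujan Math.\ Soc.\ \textbf{22} (2007), 205--257.

\bibitem{Cos} M.~Costantini, \emph{Lyapunov exponents, holomorphic flat bundles and de Rham moduli space}, arXiv:1810.12623.

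\bibitem{dCZ} M.~A.~de Cataldo and S.~Zhang, \emph{Projective completion of moduli of $t$-connections on curves in positive and mixed characteristic}, Adv.\ Math.\ \textbf{401} (2022); arXiv:2104.12209.

\bibitem{DD} B.~Deroin and R.~Dujardin, \emph{Complex projective structures: Lyapunov exponent, degree, and harmonic dimension}, Duke Math.\ J.\ \textbf{166} (2017), 2643--2695.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math.\ 224, Springer, 1971.

\bibitem{GLZ} L.~Guillop\'e, K.~Lin and M.~Zworski, \emph{The Selberg zeta function for convex co-compact Schottky groups}, Comm.\ Math.\ Phys.\ \textbf{245} (2004), 149--176.

\bibitem{HP} J.~Holstein and M.~Porta, \emph{Analytification of mapping stacks}, arXiv:1812.09300.

\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, in Algebraic Geometry (Copenhagen, 1978), Lecture Notes in Math.\ 732, Springer, 1979, 233--243.

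\bibitem{PT} J.~Pila and J.~Tsimerman, \emph{Ax--Schanuel and the rank one Riemann--Hilbert correspondence}, arXiv:2610.09714.

\bibitem{Porta} M.~Porta, \emph{The derived Riemann--Hilbert correspondence}, arXiv preprint, March 2017.

\bibitem{SW} G.~Segal and G.~Wilson, \emph{Loop groups and equations of KdV type}, Publ.\ Math.\ IH\'ES \textbf{61} (1985), 5--65.

\bibitem{Simon} B.~Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer.\ Math.\ Soc., 2005.

\bibitem{SimSub} C.~Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{26} (1993), 361--401.

\bibitem{SimI} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ.\ Math.\ IH\'ES \textbf{79} (1994), 47--129.

\bibitem{SimII} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ.\ Math.\ IH\'ES \textbf{80} (1994), 5--79.

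\bibitem{SimHF} C.~Simpson, \emph{The Hodge filtration on nonabelian cohomology}, in Algebraic Geometry (Santa Cruz, 1995), Proc.\ Sympos.\ Pure Math.\ 62, Part 2, Amer.\ Math.\ Soc., 1997, 217--281.

\bibitem{SimAsy} C.~Simpson, \emph{Asymptotics for general connections at infinity}, Ast\'erisque \textbf{297} (2004); arXiv:math/0311531.

\bibitem{Vin} E.~B.~Vinberg, \emph{On invariants of a set of matrices}, J.\ Lie Theory \textbf{6} (1996), 249--269.

\end{thebibliography}

\end{document}
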